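\documentclass[11pt,a4paper]{llncs}

\usepackage{fullpage}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\Order}{\mathrm{O}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\given}{\,|\,}
\newcommand{\Rec}{\mathrm{Rec}}
\newcommand{\secr}{\mathrm{sec}}
\renewcommand{\Pr}{\mathbb{P}}

\title{A Polynomial Lower Bound for Secret Sharing on Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}

\maketitle

\begin{abstract}
We give the first polynomial lower bound on the share size of general secret-sharing schemes for graphs. In this problem, a dealer hands a share to every vertex of a graph. The endpoints of any edge must be able to reconstruct the secret, while no independent set may learn anything about it. We show that, on an explicit $n$-vertex graph, sharing a single bit requires shares of $\Omega(n^{1/4})$ bits on average. More generally, on every $d$-regular bipartite graph without $4$-cycles, the average share sizes on the two sides have product $\Omega(d)$, which is optimal.

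Previously, the best lower bound for general schemes was $\Omega(\log n)$, and polynomial bounds required the scheme to be linear or multi-linear. Our bound (1) makes no assumption on the structure of the scheme; (2) allows a small constant error in both reconstruction and privacy; and (3) extends to robust conditional disclosure of secrets. The proof resembles the randomized \textsf{Augmented Index} reduction that Dark and Konrad [CCC 2020] developed for dynamic graph streams.
\end{abstract}

\section{Introduction}
Secret sharing was introduced by Shamir \cite{s79} and Blakley \cite{b79} and extended to arbitrary access structures by Ito et al. \cite{isn87}. The most basic access structures whose complexity is not understood are those given by a graph. The parties are the vertices, and a set of parties is authorized if and only if it contains an edge. Such structures have been studied for more than thirty years (e.g. \cite{bd91,cdgv93,s94,d95,bddv97,c07,bf20}), and the objective is to make the shares as short as possible.

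Every $n$-vertex graph admits a scheme for a one-bit secret with shares of $\Order(n/\log n)$ bits, by a covering theorem of Erd\H{o}s and Pyber \cite{ep97}. Lower bounds have remained exponentially smaller. Van Dijk \cite{d95} and Blundo et al. \cite{bddv97} gave graphs that require shares of unbounded size, and Csirmaz \cite{c07} showed that the hypercube requires $\Omega(\log n)$ bits on average. To the best of our knowledge, no better bound is known for any graph (see the discussions in \cite{bf20,b23}). In particular, it was open whether all graphs admit schemes with poly-logarithmic shares.

More is known in neighboring settings. Beimel et al. \cite{bgp97} proved that \emph{linear} schemes for certain graphs need total share size $\Omega(n^{3/2})$. Beimel \cite{b23} proved a bound of $\Omega(n^{2-1/(k-1)}/k)$ on the total share size of general schemes for $k$-uniform hypergraphs with $3 \le k \le \log n$, which leaves graphs as the remaining case. There were also reasons to expect that non-linear schemes might be very efficient on graphs. Shares of $n^{o(1)}$ bits suffice for every graph if privacy is only required for non-adjacent pairs \cite{lvw17}, and they suffice for almost all graphs even with full privacy \cite{bf20}.

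\vspace{0.1cm}
\textbf{Our Results.}
We show that graphs require shares of polynomial size. Consider a bipartite graph with two sides of equal size, in which all degrees lie between $d$ and $2d$ and any two vertices on the first side have at most $\lambda$ common neighbors. We prove that, in every scheme for $\ell$-bit secrets, the average share sizes $h_A$ and $h_B$ on the two sides satisfy
\[
 h_A \cdot h_B = \Omega(\ell d/\lambda)
\]
(Theorem~\ref{thm:main}). For $\ell=\lambda=1$, a simple scheme attains this product up to a constant factor.

For the incidence graph of points and lines in a plane, we obtain that a one-bit secret requires total share size $\Omega(n^{5/4})$, and hence some share of $\Omega(n^{1/4})$ bits. The previous bounds were $\Omega(n \log n)$ and $\Omega(\log n)$, respectively. Polynomial shares are also necessary for random bipartite graphs with edge probability $n^{-\gamma}$, for every constant $0<\gamma<1$. Finally, we show that $t$-robust conditional disclosure of secrets requires messages of $\Omega(t^{1/4})$ bits. All bounds hold for schemes with statistical error $1/100$.

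Our results have two limitations. First, a polynomial gap to the upper bound of $\Order(n/\log n)$ remains. Second, our bound on the share size is $\Omega(\sqrt{\ell}\, n^{1/4})$ and thus does not grow linearly with $\ell$. It gives a polynomial ratio between share length and secret length for $\ell \le n^{1/2-\Omega(1)}$, but it says nothing about this ratio for arbitrarily long secrets.

\vspace{0.1cm}
\textbf{The Entropy Method.}
The lower bounds of \cite{d95,bddv97,c07} follow the approach of Capocelli et al. \cite{cdgv93}. One considers a single execution of the dealer and combines Shannon's inequalities for the entropies of sets of shares. This yields bounds that are close to $d/2$ on suitable graphs of degree $d$. However, the known constructions have a number of vertices that is exponential in $d$, so the bounds are at most logarithmic in $n$.

\vspace{0.1cm}
\textbf{The One-way Model of Communication.}
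We instead use many correlated executions of the dealer to build a one-way communication protocol. This resembles the strategy by which Dark and Konrad \cite{dk20} obtained optimal lower bounds for matching and vertex cover in insertion-deletion streams. Their reduction is from a two-dimensional version of \textsf{Augmented Index}, and it has two components. Bob uses the part of Alice's input that he knows in order to isolate the queried bit. In addition, the input is masked and permuted at random, so that the algorithm, which is a black box, cannot work against that particular bit.

In our reduction, the black box is the secret-sharing scheme. Bob's side information gives him the one share that isolates the queried bit. The randomization makes Alice's encoding symmetric under the reversal of time, and this prevents the scheme from erasing that bit quickly.

\vspace{0.1cm}
\textbf{Our Techniques.}
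Let the parties be the $q^2$ points and the $q^2$ non-vertical lines of the plane $\mathbb{F}_q^2$, with edges given by incidence. Suppose that a perfect scheme shares one bit using $K$-bit shares. A line $a$ together with all points outside $a$ is an independent set. We can therefore re-deal the shares with a secret of our choice while keeping the shares of this set fixed. We call this a \emph{move at $a$}.

Alice holds $T$ bits, which she masks with public random bits. Starting from a public sharing, she makes moves at random lines $a_1,\dots,a_T$, and she uses her $i$-th masked bit as the secret in move $i$. Bob knows her first $i-1$ bits. He can thus replay the first $i-1$ moves and learn the share $u$ that $a_i$ holds during move $i$. Immediately after this move, $u$ together with the share of any point on $a_i$ reveals the $i$-th bit. Suppose that this is still true for most points on $a_i$ after all $T$ moves. Every point lies on about $T/q$ of the chosen lines, so its final share solves an instance of \textsf{Augmented Index} of this length. It follows that $K=\Omega(T/q)$.

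It remains to determine how large $T$ can be. Two lines meet in at most one point, so every later move changes the fraction of points on $a_i$ that decode incorrectly with $u$ by at most $1/q$. This only allows $T=\Order(q)$, which gives nothing. Indeed, after $q \log q$ moves, essentially all shares on $a_i$ have been re-dealt.

The key observation is that, due to the randomization, the sequence of sharings is a stationary \emph{reversible} Markov chain. A function of such a chain that changes by at most $1/q$ per step has sub-Gaussian displacement of order $\sqrt{T}/q$, rather than $T/q$. For every fixed $u$, the fraction of incorrect points therefore changes noticeably only with probability $\exp(-\Omega(q^2/T))$. There are just $2^K$ values of $u$, so we can take $T=\Theta(q^2/K)$. We obtain $K^2=\Omega(q)$.

The displacement bound uses the forward-backward martingale decomposition of Lyons and Zheng \cite{lz88}, in the discrete form of Naor et al. \cite{npss06}. In the formal proof, we replace the union bound over $u$ by an entropy bound in the style of Russo and Zou \cite{rz16}, which lets us deal with average share sizes. We include proofs of both facts.

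\vspace{0.1cm}
\textbf{Further Related Work.}
For arbitrary access structures, Csirmaz \cite{c97} proved that some share must have $\Omega(n/\log n)$ bits. We do not improve on this bound. Graphs without $4$-cycles also underlie the bound for linear schemes in \cite{bgp97}. Re-sampling variables conditioned on others is the device behind the non-Shannon inequality of Zhang and Yeung \cite{zy98}. One-way communication was used by Gay et al. \cite{gkw15} to prove logarithmic lower bounds for general protocols for conditional disclosure of secrets.

\vspace{0.1cm}
\textbf{Outline.}
In Section~\ref{sec:index}, we introduce the communication problem \textsf{Augmented Local Index} and bound its complexity. In Section~\ref{sec:sharing}, we turn a secret-sharing scheme into a protocol for this problem and derive our main results. Section~\ref{sec:cds} treats robust conditional disclosure of secrets.

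\section{Augmented Local Index} \label{sec:index}
Our communication problem is a version of \textsf{Augmented Index} \cite{mnsw98} in which Alice writes many messages and Bob reads only one of them. Since we allow schemes with imperfect privacy, we state it for inputs that are unpredictable but not necessarily uniform. Throughout, random variables take finitely many values, entropy is measured in bits, and $H_2$ denotes the binary entropy function.

\begin{problem}[\textsf{Augmented Local Index}]
An instance of $\textsf{LInd}^{T,d,\ell}$ over a finite set $B$ consists of jointly distributed random variables $R, X_0,\dots,X_T$. The variable $R$ is public and determines sets $N_1,\dots,N_T \subseteq B$, each of size at least $d \ge 1$. For $i \in [T]$, the variable $X_i$ determines a label $Z_i \in \{0,1\}^\ell$. Writing $X_{<i}=(X_0,\dots,X_{i-1})$, we require that
\begin{equation}\label{eq:unpredictable}
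 H(Z_i \given X_{<i}, R=r) \ge 0.9\,\ell \qquad \text{for all $i \in [T]$ and all $r$ in the support of $R$.}
\end{equation}
Alice holds $X_0,\dots,X_T$ and computes a message $M_b$ for every $b \in B$. Bob receives a uniform random index $i \in [T]$, a uniform random element $b \in N_i$, the prefix $X_{<i}$, and the message $M_b$. His task is to output $Z_i$. The \emph{cost} of a protocol is $\sum_{b \in B} H(M_b)$.
\end{problem}

If $|B|=1$ and the $X_i=Z_i$ are independent uniform bits, then this is \textsf{Augmented Index}. The usual chain rule argument for that problem extends as follows.

\begin{theorem}\label{thm:index}
Every protocol for an instance of $\textsf{LInd}^{T,d,\ell}$ that errs with probability at most $1/10$ has cost at least $0.3\, T d \ell$.
\end{theorem}
\begin{proof}
Let $J(r,i,b) = I(Z_i ; M_b \given X_{<i}, R=r) \ge 0$. Since $X_i$ determines $Z_i$, the chain rule gives, for every $r$ and $b$,
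\[
 H(M_b \given R=r) \ \ge\ \sum_{i=1}^T I(X_i ; M_b \given X_{<i}, R=r) \ \ge\ \sum_{i=1}^T J(r,i,b) \ .
\]
We sum over $b$, average over $r$, and keep only the terms with $b \in N_i$. Since $|N_i| \ge d$, we obtain
\[
 \sum_{b \in B} H(M_b) \ \ge\ \Exp_r \sum_{i=1}^T \sum_{b \in N_i} J(r,i,b) \ \ge\ T d \cdot \Exp_{r,i,b}\, J(r,i,b) \ ,
\]
where $(r,i,b)$ is distributed as in the problem.

Let $\varepsilon(r,i,b)$ be Bob's error probability given $r$, $i$ and $b$. By (\ref{eq:unpredictable}) and Fano's inequality,
\[
 J(r,i,b) \ \ge\ 0.9\,\ell - H_2(\varepsilon(r,i,b)) - \varepsilon(r,i,b)\, \ell \ .
\]
The function $H_2$ is concave and increases on $[0,1/2]$, and $\varepsilon$ has mean at most $1/10$. Hence, the mean of $J$ is at least $0.8\,\ell - H_2(0.1) \ge 0.3\,\ell$, where we used $H_2(0.1) < 0.47$ and $\ell \ge 1$. \qed
\end{proof}

\section{Secret Sharing on Graphs} \label{sec:sharing}
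Let $\delta = 1/100$. A \emph{scheme} for a graph $G$ and $\ell$-bit secrets specifies, for every $s \in \{0,1\}^\ell$, a distribution over assignments of shares to the vertices, such that the following holds.
\begin{itemize}
 \item \emph{Correctness.} For every edge $ab$, there is a function $\Rec_{ab}$ which, for every $s$, maps the shares of $a$ and $b$ to $s$ with probability at least $1-\delta$. We extend $\Rec_{ab}$ arbitrarily to pairs of share values that never occur together.
 \item \emph{Privacy.} For every independent set $U$ and any two secrets, the two joint distributions of the shares of $U$ are within total variation distance $\delta$.
\end{itemize}
Perfect schemes are a special case.

A \emph{state} $x$ consists of a secret $\secr(x)$ and a share $x[v]$ for every vertex $v$. We write $x[U]$ for the tuple of shares of a set $U$. Let $\pi$ be the distribution of the state when the secret is uniform, and let $h_v = H(X[v])$ for $X \sim \pi$. If the share of $v$ is a $K$-bit string, then $h_v \le K$, so it suffices to bound these entropies from below.

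For the rest of this section, we fix parameters $d,\lambda \ge 1$ and a bipartite graph $G=(A,B,E)$ with $|A|=|B|=m$. We write $N(v)$ for the neighborhood of $v$, and we assume that
\begin{equation}\label{eq:graph}
 d \le |N(v)| \le 2d \ \text{ for all } v \in A \cup B, \qquad |N(a) \cap N(a')| \le \lambda \ \text{ for all distinct } a,a' \in A \ .
\end{equation}
We also fix a scheme for $G$, and we let $h_A = \frac1m \sum_{a \in A} h_a$ and $h_B = \frac1m \sum_{b \in B} h_b$.

\subsection{Reduction}
For $a \in A$, consider the independent set
\[
 U_a = \{a\} \cup (B \setminus N(a)) \ .
\]
A \emph{move at $a$} replaces a state $x$ in the support of $\pi$ by a sample $y$ from $\pi$ conditioned on $y[U_a]=x[U_a]$. Let $P_a(x,y)$ denote its transition probabilities. If $x[U_a]=y[U_a]$, then
\[
 \pi(x) P_a(x,y) = \frac{\pi(x)\pi(y)}{\Pr_{X \sim \pi}[X[U_a]=x[U_a]]} \ ,
\]
and otherwise $\pi(x) P_a(x,y)=0$. This quantity is symmetric in $x$ and $y$. Thus $P_a$ is reversible with respect to $\pi$, and in particular it preserves $\pi$.

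Let $T$ be a positive integer to be chosen later. The public variable is $R=(a_1,\dots,a_T)$, a sequence of independent uniform vertices of $A$, and we set $N_i = N(a_i)$. The state $X_0 \sim \pi$ is independent of $R$, and $X_i$ is obtained from $X_{i-1}$ by a move at $a_i$. The labels are $Z_i = \secr(X_i)$.

\textbf{Protocol.} For every $b \in B$, Alice's message is the final share $M_b = X_T[b]$. Given $i$ and $b \in N(a_i)$, Bob looks up the share $X_{i-1}[a_i]$ in his prefix and outputs
\[
 \Rec_{a_i b}\big(X_{i-1}[a_i],\, M_b\big) \ .
\]
Every $X_i$ has distribution $\pi$, even when conditioned on $R$. The cost of this protocol is therefore exactly $m \cdot h_B$.

\subsection{Analysis}
We first check that the construction is a valid instance of our communication problem.

\begin{lemma}\label{lem:basic}
The variables $R,X_0,\dots,X_T$ form an instance of $\textsf{LInd}^{T,d,\ell}$. Furthermore, $h_v \ge 0.8\,\ell$ for every vertex $v$.
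\end{lemma}
\begin{proof}
Let $X \sim \pi$ and $S=\secr(X)$, and let $V = X[U]$ for an independent set $U$. By privacy, we can couple $(S,V)$ with a variable $V'$ that is independent of $S$ and satisfies $\Pr[V \neq V'] \le \delta$. To do so, we let $V'$ be distributed as the shares of $U$ for one fixed secret, and we couple it optimally with $V$ for each value of $S$. Let $C$ be the indicator of $V \ne V'$. Then
\[
 I(S;V) \ \le\ I(S;V') + I(S;C \given V') + I(S;V \given V',C) \ \le\ 0 + H_2(\delta) + \delta \ell \ \le\ 0.1\,\ell \ ,
\]
since $H_2(\delta) < 0.09$. Hence, $H(S \given X[U]) \ge 0.9\,\ell$.

Now fix the value of $R$. Given $X_{<i}$, the label $Z_i$ is distributed as $S$ conditioned on $X[U_{a_i}] = X_{i-1}[U_{a_i}]$. Since $X_{i-1} \sim \pi$, the entropy in (\ref{eq:unpredictable}) equals $H(S \given X[U_{a_i}])$, which is at least $0.9\,\ell$.

For the second claim, let $w$ be a neighbor of $v$. By correctness and Fano's inequality,
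\[
 h_v \ \ge\ H(S \given X[w]) - H(S \given X[v],X[w]) \ \ge\ 0.9\,\ell - (H_2(\delta)+\delta \ell) \ \ge\ 0.8\,\ell \ .
\]
\qed
\end{proof}

The next two lemmas concern a general Markov chain $Y_0,\dots,Y_t$ on a finite set, which is stationary and reversible and has transition matrix $P$. We say that a real function $F$ on the states is \emph{$(\beta,\nu)$-slow} if
\[
 |F(y')-F(y)| \le \beta \ \text{ whenever } P(y,y')>0, \qquad \sum_{y'} P(y,y') \big(F(y')-F(y)\big)^2 \le \nu \ \text{ for all } y \ .
\]
We begin with the forward-backward martingale argument of \cite{lz88,npss06}.

\begin{lemma}\label{lem:diffusive}
If $F$ is $(\beta,\nu)$-slow and $0<\theta \le \frac{1}{4\beta}$, then
\[
 \Exp \exp\big(\theta (F(Y_t)-F(Y_0))\big) \ \le\ \exp(\theta \beta + 2 t \theta^2 \nu) \ .
\]
\end{lemma}
\begin{proof}
Let $k = \lfloor t/2 \rfloor$ and $\bar F(y) = \sum_{y'} P(y,y')F(y')$. For odd $j<2k$, define
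\[
 D_j^+ = F(Y_{j+1}) - \bar F(Y_j) \qquad \text{and} \qquad D_j^- = F(Y_{j-1}) - \bar F(Y_j) \ .
\]
Let $D^+$ and $D^-$ be the respective sums over these $k$ values of $j$. The terms $\bar F(Y_j)$ cancel in the difference, and thus
\[
 F(Y_{2k}) - F(Y_0) = D^+ - D^- \ .
\]
Conditioned on $Y_0,\dots,Y_j$, the variable $D_j^+$ has mean $0$, variance at most $\nu$, and absolute value at most $2\beta$. We have $|2\theta D_j^+| \le 1$, and $e^z \le 1+z+z^2$ holds for $|z| \le 1$. Hence, for either choice of sign,
\[
 \Exp\big[ e^{\pm 2\theta D_j^+} \,\big|\, Y_0,\dots,Y_j \big] \ \le\ 1+4\theta^2 \nu \ \le\ e^{4\theta^2\nu} \ .
\]
The earlier terms of $D^+$ are determined by $Y_0,\dots,Y_j$, so induction gives $\Exp\, e^{\pm 2\theta D^+} \le e^{4k\theta^2\nu}$.

By stationarity and reversibility, $(Y_{2k},\dots,Y_0)$ has the same distribution as $(Y_0,\dots,Y_{2k})$. Reversing time turns $D^+$ into $D^-$, so the same bound holds for $D^-$. By the Cauchy--Schwarz inequality,
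\[
 \Exp\, e^{\theta(D^+-D^-)} \ \le\ \big(\Exp\, e^{2\theta D^+}\big)^{1/2} \big(\Exp\, e^{-2\theta D^-}\big)^{1/2} \ \le\ e^{4k\theta^2\nu} \ \le\ e^{2t\theta^2\nu} \ .
\]
The lemma follows since $F(Y_t)-F(Y_{2k}) \le \beta$. \qed
\end{proof}

In our application, the function $F$ depends on the initial state. This is harmless as long as the choice of $F$ has small entropy.

\begin{lemma}\label{lem:selection}
Let $(F_w)_w$ be a finite family of $(\beta,\nu)$-slow functions, let $W$ be an index that is determined by $Y_0$, and let $0<\theta \le \frac{1}{4\beta}$. Then
\[
 \Exp\big[F_W(Y_t) - F_W(Y_0)\big] \ \le\ \frac{H(W) \ln 2}{\theta} + \beta + 2t\theta\nu \ .
\]
\end{lemma}
\begin{proof}
Let $\Delta_w = F_w(Y_t)-F_w(Y_0)$ and $p(w)=\Pr[W=w]$. By Jensen's inequality,
\[
 \theta\, \Exp[\Delta_W] - H(W)\ln 2 \ =\ \Exp \ln\big(p(W) e^{\theta \Delta_W}\big) \ \le\ \ln \Exp\big[p(W) e^{\theta \Delta_W}\big] \ \le\ \ln \sum_w p(w)\, \Exp\, e^{\theta \Delta_w} \ .
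\]
In the last step, we bounded one term of a non-negative sum by the whole sum. The expectations on the right are not conditioned on $W$, so Lemma~\ref{lem:diffusive} bounds the right side by $\theta\beta + 2t\theta^2\nu$. \qed
\end{proof}

We can now show that the secret of move $i$ survives the later moves.

\begin{lemma}\label{lem:error}
Suppose that $h_A \le \frac{d}{10^5 \lambda}$, and let $T = \big\lfloor \frac{m}{40000\, \lambda h_A} \big\rfloor$. Then $T \ge \frac{m}{80000\, \lambda h_A}$, and Bob errs with probability at most $1/10$.
\end{lemma}
\begin{proof}
Since $m \ge d$, we have $\frac{m}{40000 \lambda h_A} \ge 2.5$, which proves the claim on $T$. Let
\[
 \beta = \frac{\lambda}{d} \ , \qquad \nu = \frac{4\lambda}{m} \ , \qquad \theta = 100\, h_A \ .
\]
By our assumption, $\theta \le \frac{1}{4\beta}$. Lemma~\ref{lem:basic} gives $h_A \ge 0.8$, and hence $\beta \le 1/100$, $T/m \le 1/100$, and $m \ge 2$.

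Fix $i \in [T]$ and $a \in A$, and condition on $a_i=a$. The probability that $a_j=a$ for some $j>i$ is at most $T/m$. We condition further on this not happening. Then $X_i \sim \pi$, and the vertices $a_{i+1},\dots,a_T$ are uniform in $A \setminus \{a\}$ and independent of each other and of $X_i$. With $t=T-i$, the sequence $(Y_0,\dots,Y_t)=(X_i,\dots,X_T)$ is therefore a stationary Markov chain with transition matrix
\[
 P = \frac{1}{m-1} \sum_{a' \in A \setminus \{a\}} P_{a'} \ .
\]
This chain is reversible since every $P_{a'}$ is reversible with respect to $\pi$.

For a share value $u$ of $a$ and a secret $s$, define
\[
 F_{(u,s)}(x) = \frac{ \big|\{ b \in N(a) \ : \ \Rec_{ab}(u,x[b]) \neq s \}\big| }{|N(a)|} \ ,
\]
and let $W = (Y_0[a], \secr(Y_0))$. A move at $a$ preserves the share of $a$, so $X_{i-1}[a] = Y_0[a]$. Hence, under our conditioning, Bob errs with probability exactly $\Exp F_W(Y_t)$. By correctness, $\Exp F_W(Y_0) \le \delta$.

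We claim that every $F_{(u,s)}$ is $(\beta,\nu)$-slow. Let $c_{a'} = |N(a) \cap N(a')|$. Among the vertices of $B$, a move at $a'$ can only change the shares of $N(a')$. Thus, for $a' \ne a$, it changes $F_{(u,s)}$ by at most $c_{a'}/|N(a)| \le \beta$. Every vertex of $N(a)$ has degree at most $2d$, and so $\sum_{a' \neq a} c_{a'} \le 2d\,|N(a)|$. From any state, the expected squared change is therefore at most
\[
 \frac{1}{m-1}\sum_{a' \ne a} \frac{c_{a'}^2}{|N(a)|^2} \ \le\ \frac{\lambda \cdot 2d}{(m-1)\,|N(a)|} \ \le\ \frac{2\lambda}{m-1} \ \le\ \nu \ ,
\]
which proves the claim.

By Lemma~\ref{lem:basic}, we have $H(W) \le h_a+\ell \le \frac94 h_a$, and thus $H(W) \ln 2 \le 2h_a$. Lemma~\ref{lem:selection} now yields
\[
 \Exp F_W(Y_t) \ \le\ \delta + \frac{2h_a}{\theta} + \beta + 2T\theta\nu \ \le\ \frac{1}{100} + \frac{h_a}{50\, h_A} + \frac{1}{100} + \frac{1}{50} \ .
\]
We average over $a$, which turns $h_a$ into $h_A$, and we add the probability $T/m$ that $a$ is chosen again. For every $i$, Bob thus errs with probability at most $7/100$. \qed
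\end{proof}

\begin{theorem}\label{thm:main}
Let $G=(A,B,E)$ be a bipartite graph with $|A|=|B|$ that satisfies (\ref{eq:graph}). Then every scheme for $G$ and $\ell$-bit secrets has
\[
 h_A \cdot h_B \ \ge\ 10^{-6} \cdot \frac{\ell d}{\lambda} \ .
\]
This holds even if privacy is only required for single vertices and for the sets $U_a$, $a \in A$.
\end{theorem}
\begin{proof}
If $h_A > \frac{d}{10^5\lambda}$, then the bound follows from $h_B \ge 0.8\,\ell$. Otherwise, we choose $T$ as in Lemma~\ref{lem:error}. By Lemmas~\ref{lem:basic} and~\ref{lem:error}, our protocol solves an instance of $\textsf{LInd}^{T,d,\ell}$ with error at most $1/10$. Its cost is $m h_B$, so Theorem~\ref{thm:index} gives
\[
 m h_B \ \ge\ 0.3\, T d \ell \ \ge\ \frac{0.3\, m d \ell}{80000\, \lambda h_A} \ ,
\]
which implies the bound. Privacy was used only in Lemma~\ref{lem:basic}, and only for the sets named in the statement. \qed
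\end{proof}

For a prime $q$, let $G_q$ be the graph with $A=B=\mathbb{F}_q^2$ in which the line $(a^{(1)},a^{(2)}) \in A$ is adjacent to the point $(b^{(1)},b^{(2)}) \in B$ if and only if $b^{(2)} = a^{(1)} b^{(1)} + a^{(2)}$. This graph is $q$-regular, and two distinct lines have at most one common point. It yields our main result:

\begin{corollary}\label{cor:plane}
For every $n \ge 8$, there is an explicit $n$-vertex graph for which every scheme for $\ell$-bit secrets has total share size $\Omega(\sqrt{\ell}\, n^{5/4})$. In particular, sharing one bit requires a share of $\Omega(n^{1/4})$ bits.
\end{corollary}
\begin{proof}
By Bertrand's postulate, there is a prime $q$ with $\frac12\sqrt{n/2} \le q \le \sqrt{n/2}$. We pad $G_q$ to $n$ vertices with isolated vertices. Any scheme for the padded graph restricts to a scheme for $G_q$. By Theorem~\ref{thm:main} with $d=q$ and $\lambda=1$, its total share size is at least
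\[
 q^2(h_A+h_B) \ \ge\ 2q^2\sqrt{h_A h_B} \ =\ \Omega(q^{5/2}\sqrt{\ell}) \ .
\]
\qed
\end{proof}

The algebraic structure of the plane is not needed for a polynomial bound.

\begin{corollary}
Let $G$ be a random bipartite graph with $m$ vertices on each side and edge probability $p \ge C \log m/m$, for a sufficiently large constant $C$. With high probability, every scheme for $G$ and one-bit secrets has average share size $\Omega\big(\sqrt{\min\{1/p,\ mp/\log m\}}\big)$.
\end{corollary}
\begin{proof}
By Chernoff bounds and a union bound, with high probability, (\ref{eq:graph}) holds with $d=\frac23 mp$ and $\lambda = \Order(mp^2+\log m)$. We apply Theorem~\ref{thm:main} and use $h_A+h_B \ge 2\sqrt{h_Ah_B}$. \qed
\end{proof}

\subsection{A Scheme that Attains the Product Bound}
For $\ell=\lambda=1$, Theorem~\ref{thm:main} is optimal up to a constant factor on every graph to which it applies. This is witnessed by the standard scheme that covers the graph with stars (see e.g. \cite{s94}). To share a bit $s$, the dealer proceeds as follows:
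\begin{enumerate}
 \item For every $b \in B$, sample an independent uniform bit $r_b$ and give it to $b$.
 \item For every $a \in A$, give the bits $(r_b \oplus s)_{b \in N(a)}$ to $a$.
\end{enumerate}
The endpoints of an edge $ab$ hold both $r_b$ and $r_b \oplus s$, so they recover $s$. For each $b$, an independent set sees at most one of these two bits, so its view is independent of $s$. The shares have one bit on $B$ and at most $2d$ bits on $A$. Together with Theorem~\ref{thm:main}, we obtain:

\begin{theorem}
For every $d$-regular bipartite graph without $4$-cycles, the minimum of $h_A \cdot h_B$ over all schemes for one-bit secrets is $\Theta(d)$.
\end{theorem}

\section{Robust Conditional Disclosure of Secrets} \label{sec:cds}
In a protocol for \emph{conditional disclosure of secrets} (CDS) \cite{gikm00} for a predicate $f: A \times B \to \{0,1\}$, two servers hold inputs $a \in A$ and $b \in B$, respectively. They also share a secret bit and a random string. Each server sends one message to a referee, who knows $a$ and $b$ but not the random string. The referee must recover the secret if $f(a,b)=1$ and must learn nothing about it otherwise. As before, we allow error $\delta$ in both requirements.

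Applebaum et al. \cite{abnp20} introduced \emph{robust} protocols, which remain private when the random string is reused. We only need a weak form of this notion. We call a protocol \emph{$t$-robust} if privacy holds against a referee who sees the first server's message on one input $a$ and the second server's messages on up to $t$ inputs $b$, all of which satisfy $f(a,b)=0$. The transformation in \cite{abnp20} makes any protocol robust at a cost that grows polynomially with $t$, and it is a central tool in their secret-sharing schemes for general access structures. We show that a polynomial cost is unavoidable.

\begin{theorem}\label{thm:cds}
For every $t \ge 4$, there is a predicate with $|A|=|B| \le t$ that has a perfect CDS protocol with messages of $\Order(\log t)$ bits, but for which every $t$-robust protocol has a message of $\Omega(t^{1/4})$ bits.
\end{theorem}
\begin{proof}
Let $q$ be a prime with $\sqrt{t}/2 \le q \le \sqrt{t}$, and let $f$ be the adjacency predicate of $G_q$.

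Given a $t$-robust protocol, we define a dealer who samples the random string once and gives each vertex the message that its server would send on that input. The endpoints of every edge can recover the secret. Every set $U_a$ contains at most $q^2 \le t$ vertices of $B$, none of which is adjacent to $a$, so privacy holds for $U_a$. Privacy for single vertices follows, since every vertex of $G_q$ belongs to some $U_a$. Theorem~\ref{thm:main} gives $h_A h_B = \Omega(q)$, and hence some message has $\Omega(\sqrt q)=\Omega(t^{1/4})$ bits.

Without robustness, we can use the standard protocol for inner products (see e.g. \cite{gkw15}). Let $r,r_1,r_2 \in \mathbb{F}_q$ be independent and uniform, and regard the secret $s$ as an element of $\mathbb{F}_q$. The second server sends $m_1 = r b^{(1)} + r_1$ and $m_2 = r b^{(2)} + r_2$. The first server sends $m_0 = s + a^{(1)} r_1 - r_2 - r a^{(2)}$. Then
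\[
 m_0 - a^{(1)} m_1 + m_2 = s - r\big(a^{(1)} b^{(1)} + a^{(2)} - b^{(2)}\big) \ .
\]
If $f(a,b)=1$, then the right side equals $s$. Otherwise, the coefficient of $r$ is non-zero. Since $r$, $m_1$ and $m_2$ are independent and uniform, the triple $(m_0,m_1,m_2)$ is then uniform for both values of $s$. \qed
\end{proof}

\end{document}
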